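\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{coralph}[theoremalph]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sX}{\mathsf{X}}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}

\title{Link Conditions for Property FW:\\ a-T-menable Hyperbolic Groups without Walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
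We construct infinite hyperbolic groups that have both the Haagerup property and Property FW. They act properly on a Hilbert space, yet they have no codimension-$1$ subgroup, and they fix a point whenever they act on a $CAT(0)$ cube complex of finite or infinite dimension. Both properties are deduced from conditions on the links of a triangle complex that lies exactly on the boundary of the spectral criterion for Property $(T)$. We verify the conditions for graphs built from polynomials over finite fields. The resulting groups are explicit triangles of finite $2$-groups, and are virtually the fundamental groups of finite, locally $CAT(-1)$, $2$-dimensional complexes.
\end{abstract}

\section{Introduction}

\subsection{Between cubulation and Property $(T)$}

The links of a $2$-complex can force opposite kinds of behaviour on a group acting geometrically on it. If the links expand well, then the group has Property $(T)$ \cite{Zuk,BS}. If they have enough well-separated cutsets, then the group acts properly on a $CAT(0)$ cube complex, as shown by Ashcroft \cite{Ash20}. In the second case the group has the \emph{Haagerup property}, or is \emph{a-T-menable}: it has a metrically proper isometric action on a Hilbert space \cite{CMV}.

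It is natural to ask how much of the last implication can be reversed. A countable group has the Haagerup property if and only if it acts properly on a space with \emph{measured} walls \cite{CMV,CDH}, and so the question is whether measured walls can be traded for discrete ones. The strongest way for this to fail is \emph{Property FW}: every cellular action on a $CAT(0)$ cube complex, of any dimension, has a fixed point. A finitely generated group has Property FW if and only if each of its Schreier graphs has at most one end, that is, it has no codimension-$1$ subgroup \cite{Sag,Cor13}.

Cornulier observed that the a-T-menable group $SL_2(\Z[\sqrt2])$ has Property FW \cite{Cor13,Cor15}. The proof combines bounded generation with Haglund's theorem that distorted elements are elliptic in cube complexes \cite{Hag}, and neither tool is of use in a hyperbolic group. The Rips construction of Ollivier--Wise \cite{OW} turns this example into a hyperbolic group with Property FW and without Property $(T)$, but that group has an infinite Kazhdan subgroup and so is not a-T-menable. Cocompact lattices in $SU(n,1)$, $n\geq2$, are a-T-menable and are not cocompactly cubulated \cite{DP}. However, many of them virtually surject onto $\Z$, and to our knowledge none is known to have Property FW.

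In this paper we show that an infinite hyperbolic group can have both properties, and that this already happens in dimension $2$. We work with triangle complexes whose vertices have three types and whose links $L_1,L_2,L_3$ are $q$-regular. If the second eigenvalue of $L_j$ is $q\cos\alpha_j$, then the angle form of the spectral criterion gives Property $(T)$ when $\alpha_1+\alpha_2+\alpha_3>\pi$ \cite{EJ,Kas,CCKW}. Our groups are found in the case of equality. Call integers $q\geq3$ and $0<m_1,m_2,m_3<q$ \emph{critical} if
\[
\sum_{j=1}^3\arccos\sqrt{m_j/q}=\pi .
\]
The remaining terms in the next statement are defined in Section \ref{subsec:conditions}. Each is a property of a single finite graph.

\begin{theoremalph}\label{thm:main}
Let $q,m_1,m_2,m_3$ be critical, and let $X$ be a simply connected triangle complex whose links $L_1,L_2,L_3$ are $q$-regular and have girth at least $8$.
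\begin{enumerate}[label=(\roman*)]
\item Suppose that each $L_j$ has an $m_j$-model, which is faithful for $j=1$ and strongly faithful for $j=2,3$. Then there are $\varepsilon>0$, an isometric action of $\Aut(X)$ on a Hilbert space $\mathcal H$, and an equivariant map $b\colon X^{(0)}\to\mathcal H$ such that
\[
\|b(x)-b(y)\|^2\geq\varepsilon\lfloor d(x,y)/5\rfloor
\]
for all vertices $x,y$. In particular, every group acting properly discontinuously on $X$ has the Haagerup property.
\item Suppose that each $L_j$ has second eigenvalue $\sqrt{qm_j}$, and that $L_1$ is antipodal. Suppose also that the three links are $p$-saturated for some prime $p$ that divides $m_2$ and does not divide $q$. Then every group acting freely and cocompactly on $X$ has Property FW.
\end{enumerate}
\end{theoremalph}

An earlier link condition for the Haagerup property is due to Ashcroft \cite{Ash21}. It builds measured walls from the cutsets and gluing equations used in \cite{Ash20}, and in the presence of a cocompact lattice the same data produce a codimension-$1$ subgroup. The work closest to part (i) is that of Caprace--Lou\'e--Thom \cite{CLT}, who prove the Haagerup property for groups acting properly and chamber-transitively on buildings of compact hyperbolic type lying strictly on the non-Kazhdan side of the spectral threshold. Like them, we establish the positivity of a quadratic form along a suitable exhaustion of the complex. Our complexes are not buildings, and part (ii) depends on their being exactly at the threshold.

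\subsection{Applications of the main theorem}

The two sets of hypotheses in Theorem \ref{thm:main} can be met simultaneously. For $q$ a large power of $2$ we do this with
\[
(m_1,m_2,m_3)=(3q/8,\;3q/8,\;q/16)\qquad\text{and}\qquad p=3,
\]
using links defined by the polynomials of degree at most $m_j$ over $\F_q$. The group $G_q$ below is the fundamental group of a triangle of finite $2$-groups with edge groups $(\F_q,+)$; see Definition \ref{def:group}.

\begin{coralph}\label{cor:groups}
Let $q=2^n$ with $n\geq10$. The generalized triangle group $G_q$ is non-elementary hyperbolic, has the Haagerup property, and has Property FW. It has a finite-index subgroup that is the fundamental group of a finite, locally $CAT(-1)$, $2$-dimensional complex.
\end{coralph}

As far as we know, these are the first infinite hyperbolic groups with both properties. They show that measured walls cannot in general be made discrete, even in the negatively curved $2$-complexes for which the cubulation criterion of \cite{Ash20} was designed.

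\begin{coralph}\label{cor:walls}
There is an infinite torsion-free hyperbolic group of geometric dimension $2$ that acts properly on a space with measured walls and has no codimension-$1$ subgroup, quasiconvex or not. Each of its finite-index subgroups has finite abelianization, and none of them splits non-trivially as an amalgam or an HNN extension.
\end{coralph}

\subsection{Structure of the paper}

Criticality says that the three spectral angles are those of a Euclidean triangle $\Delta$. For the Haagerup property, we realize the star of each vertex in a Euclidean space with all faces congruent to $\Delta$, and glue these realizations together one vertex at a time, keeping each new direction orthogonal to the old ones.

For Property FW, a codimension-$1$ subgroup $H$ provides a non-constant harmonic function on $H\backslash X$ with finite flux. At the threshold, the identity behind the spectral criterion forces this function to be an eigenfunction on every link. This step is modelled on the use of pluriharmonic functions to study ends of K\"ahler manifolds \cite{NR,DG}. Eigenfunctions of this kind do exist on $X$, as part (i) shows, so a further obstruction is needed, and it is arithmetic. Finite flux makes the increments of the function $p$-adically bounded, while passing once around the three vertex types strictly decreases the bound.

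Section \ref{sec:haagerup} contains the definitions and the proof of Theorem \ref{thm:main}(i), and Section \ref{sec:fw} proves Theorem \ref{thm:main}(ii). In Section \ref{sec:application} we construct the links and deduce Corollaries \ref{cor:groups} and \ref{cor:walls}. No computer calculation is used.

\section{The Haagerup property for groups acting on triangle complexes}\label{sec:haagerup}

We state the link conditions in Section \ref{subsec:conditions}. In Section \ref{subsec:order} we find good orders in which to list the vertices of $X$. These are used to build a Hilbert space in Section \ref{subsec:hilbert}, and to prove that the action on it is proper in Section \ref{subsec:proper}.

\subsection{Some link conditions}\label{subsec:conditions}

Let $L$ be a finite, connected, $q$-regular bipartite graph of girth at least $8$. We call the vertices in its two parts \emph{points} and \emph{lines}, and write $x\in\ell$ if the point $x$ is adjacent to the line $\ell$. Isomorphisms are required to send points to points.

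\begin{definition}[\emph{Triangle complex}]
A \emph{triangle complex with links $L_1,L_2,L_3$} is a $2$-dimensional simplicial complex $X$ whose vertices have types in $\Z/3$, with the following property. If $v$ has type $j$, then $\Lk(v)$ is isomorphic to $L_j$, the points being the neighbours of type $j+1$ and the lines being the neighbours of type $j-1$. Automorphisms and actions are required to preserve types, and $d$ denotes the combinatorial metric on the $1$-skeleton.
\end{definition}

We orient each edge from type $j$ to type $j+1$. Thus $v\to w$ means that $w$ is a point of $\Lk(v)$, or equivalently that $v$ is a line of $\Lk(w)$. Given critical integers, put $c_j=\sqrt{m_j/q}$ and fix a Euclidean triangle $\Delta$ whose angle at the vertex of type $j$ is $\arccos c_j$. For an edge $vw$ of $X$, let $|vw|$ be the length of the corresponding side of $\Delta$. If $v$ has type $j$, and $x$ and $\ell$ are a point and a line of its link, put
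\[
\kappa_j=\frac{|v\ell|}{c_j|vx|}.
\]
Since $\Delta$ is acute we have $\kappa_j>1$. Moreover $\kappa_1\kappa_2\kappa_3=(c_1c_2c_3)^{-1}$.

\begin{definition}[\emph{Model}]\label{def:model}
Let $0<m<q$ and $c=\sqrt{m/q}$. Let $W$ be a Euclidean space spanned by unit vectors $\xi_w$ indexed by the vertices of $L$, and let $W(w)$ be the span of the $\xi_a$ with $a$ equal or adjacent to $w$. This is an \emph{$m$-model} of $L$ if:
\begin{enumerate}[label=\roman*)]
\item $\langle\xi_w,\xi_{w'}\rangle$ equals $c$ if $w,w'$ are adjacent, and equals $(m-1)/(q-1)$ if they are at distance $2$;
\item for each point $x$ and distinct lines $\ell,\ell'$ through $x$, the orthogonal complement of $\spn(\xi_x,\xi_\ell)$ in $W(\ell)$ is orthogonal to $W(x)+W(\ell')$.
\end{enumerate}
\end{definition}

Suppose that the vertices $a$ of a simplex $\sigma$ have been assigned vectors $b_a$. We say that $\sigma$ \emph{carries} a vector if the vector can be written as $\sum_{a\in\sigma}\beta_ab_a$ with $\sum\beta_a=1$ and every $\beta_a\neq0$. Negative coefficients are allowed.

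\begin{definition}[\emph{Faithful and strongly faithful}]
An $m$-model is \emph{faithful} if the following holds for every $\kappa>1$: on assigning $\xi_x$ to each point $x$ and $\kappa c\,\xi_\ell$ to each line $\ell$, no vector is carried by two different simplices of $L$.

It is \emph{strongly faithful} if for all distinct non-adjacent vertices $w,w'$, the space $W(w)\cap W(w')$ is $\R\xi_a$ when $w$ and $w'$ have a common neighbour $a$, and is $0$ otherwise.
\end{definition}

\begin{remark}\label{rem:invariant}
We may always assume that $\Aut(L)$ acts orthogonally on a model, permuting the vectors $\xi_w$. To arrange this, replace $\xi_w$ by $|\Aut(L)|^{-1/2}(\xi_{gw})_{g\in\Aut(L)}$, which averages the inner products. Condition i) is preserved. Given i), condition ii) is a system of linear equations in the inner products, so it is also preserved. Projection to the coordinate $g=1$ takes the new model to a multiple of the old one, and by i) it is injective on each $W(w)$. Hence both kinds of faithfulness are preserved.
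\end{remark}

The conditions for Property FW concern eigenfunctions. The \emph{second eigenvalue} of $L$ is the second largest eigenvalue of its adjacency matrix, and $E(L)$ denotes the corresponding space of real eigenfunctions.

\begin{definition}[\emph{Antipodal and saturated}]
The graph $L$ is \emph{antipodal} if it has an automorphism $z$ of order $2$ such that $f\circ z=-f$ for all $f\in E(L)$.

For a prime $p$, it is \emph{$p$-saturated} if for every $f\in E(L)$, the value of $f$ at any point is a linear combination of the line sums $\sum_{x\in\ell}f(x)$ whose coefficients are rational numbers with denominators prime to $p$.
\end{definition}

For the rest of this section, $X$ is as in Theorem \ref{thm:main}(i).

\subsection{Adding vertices one at a time}\label{subsec:order}

We identify a set of vertices with the full subcomplex that it spans. A non-empty set $Y$ of vertices is \emph{convex} if it contains every combinatorial geodesic between two of its elements. Let $N(Y)$ be the set of vertices at distance at most $1$ from $Y$. The complex $X$ is systolic, and so it has the following properties; see \cite[\S1 and \S7]{JS} and \cite[Proposition 4.9]{HS}.
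\begin{enumerate}[label=(S\arabic*)]
\item $X$ is a flag complex.
\item A connected set $Y$ is convex if for each $v\in Y$, no vertex of $\Lk(v)-Y$ is adjacent to two vertices of $\Lk(v)\cap Y$.
\item If $Y$ is convex then so is $N(Y)$. Furthermore, for each simplex $\sigma$ in $N(Y)-Y$, the vertices of $Y$ adjacent to every vertex of $\sigma$ form a non-empty simplex $\pi_Y(\sigma)$.
\end{enumerate}

\begin{definition}
A vertex $v\notin Y$ is \emph{addable} to $Y$ if $\Lk(v)\cap Y$ either is a single line, or consists of one point together with a possibly empty set of lines through that point. Write $Y\preceq Y'$ if $Y'$ is obtained from $Y$ by successively adjoining finitely many addable vertices.
\end{definition}

\begin{lemma}\label{lem:convex}
If $Y\subseteq Y'$ are finite and convex, then $Y\preceq Y'$.
\end{lemma}

\begin{proof}
The set $Y'\cap N(Y)$ is convex, and is larger than $Y$ unless $Y=Y'$. By induction we may therefore assume that $Y'\subseteq N(Y)$.

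We claim that $N(Y)-Y$ contains no directed cycle. Suppose that $v_0\to v_1\to\dots\to v_n=v_0$ is one. By (S3) there is $w_i\in Y$ adjacent to $v_i$ and $v_{i+1}$. Triangles are cyclically oriented, so $v_{i+1}\to w_i\to v_i$. Thus $w_{i-1}$ and $w_i$ are distinct vertices of $\pi_Y(v_i)$, and hence are adjacent. The path $w_{i-1},v_i,v_{i+1},w_{i+1}$ in $\Lk(w_i)$ does not backtrack, so its ends are at distance $3$ in this link. If we make all triangles equilateral and Euclidean, then $X$ is $CAT(0)$ and the $w_i$ trace out a closed local geodesic. This is impossible.

We may therefore list $Y'-Y$ so that $v'$ precedes $v$ whenever $v'\to v$. Let $v'\notin Y$ be a neighbour of $v$ that precedes it. Then $v'$ is a line of $\Lk(v)$, and by (S3) it passes through a point of $\pi_Y(v)$. The simplex $\pi_Y(v)$ contains at most one point. If it contains none, then it is a single line and there is no such $v'$. If it contains one, then all other earlier neighbours of $v$ are lines through it. In both cases $v$ is addable.
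\end{proof}

Geodesics need not be convex, but the following substitute is enough for us.

\begin{lemma}\label{lem:geodesic}
Any two vertices $x,y$ are joined by a geodesic $\gamma$ such that $\gamma\preceq I$ for some finite convex set $I$.
\end{lemma}

\begin{proof}
Let $I$ be the union of all geodesics from $x$ to $y$, and let $I_k$ be the set of its vertices at distance $k$ from $x$. Balls about $x$ are convex by (S3). Writing $\pi_k$ for the projection to the ball of radius $k$, we have $I_k=\bigcup_{v\in I_{k+1}}\pi_k(v)$ for $k<d(x,y)$.

We show by downward induction that $I_k$ is a vertex or an edge. This is clear if $I_{k+1}$ is a vertex. Suppose that $I_{k+1}$ is an edge $vv'$, and let $w\in\pi_k(vv')$. Assume that $\pi_k(v)=wa$ and $\pi_k(v')=wa'$ are both edges. Then $k\geq1$, and $a\neq a'$ as their types differ. By (S3), each of $a,a'$ is adjacent to a vertex of the simplex $\pi_{k-1}(w)$. So the path $a,v,v',a'$ closes up to a cycle of length at most $6$ in $\Lk(w)$, a contradiction. Hence one of $\pi_k(v),\pi_k(v')$ equals $w$, and $I_k$ is the other. This also shows that $I_k\cup I_{k+1}$ is either a simplex or a union of two triangles along an edge.

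Next, let $v\in I_k$, and suppose that a vertex $a$ of $\Lk(v)$ is adjacent to two vertices of $\Lk(v)\cap I$. If these lie in $I_{k-1}$ and $I_{k+1}$, then $a\in I$. Otherwise they are joined by a path of length at most $2$ in $\Lk(v)\cap I$, and the girth assumption again gives $a\in I$. So $I$ is convex by (S2).

Write $I_k=\{x_k\}$ if $I_k$ is a vertex, and $I_k=\{t_k,x_k\}$ with $t_k\to x_k$ otherwise. If one of two consecutive levels is a vertex, then it is adjacent to the whole of the other level. If two consecutive levels are edges, then their two non-adjacent vertices have the same type. Comparing types, we can name these levels $I_k$ and $I_l$ so that the edges between them are exactly
\[
x_kx_l,\qquad t_kx_l,\qquad t_k\to t_l .
\]
In particular $\gamma=(x_k)_k$ is a geodesic. The $t_k$ span a disjoint union of paths, so we can adjoin them to $\gamma$ in an order in which $t_k$ precedes $t_l$ whenever $t_k\to t_l$. By the description just given, when $t_k$ is adjoined, each of its neighbours already present is equal or adjacent to $x_k$. As $x_k$ is a point of $\Lk(t_k)$, the vertex $t_k$ is addable.
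\end{proof}

\subsection{Gluing the models}\label{subsec:hilbert}

For each vertex $v$, let $W_v$ be a copy of the model of $\Lk(v)$, chosen as in Remark \ref{rem:invariant}. Define $b_v\colon N(v)\to W_v$ by $b_v(v)=0$ and $b_v(w)=|vw|\,\xi_w$. Each triangle at $v$ is sent to a copy of $\Delta$.

For an edge or triangle $\sigma$, let $S(\sigma)$ be the set of vertices of the triangles containing $\sigma$. If $e$ is an edge at $v$, then $b_v(S(e))$ consists of $q$ copies of $\Delta$ with a common side. By Definition \ref{def:model} i), the dihedral angle between any two of them has cosine
\begin{equation}\label{eq:dihedral}
\frac{(m_j-1)/(q-1)-c_j^2}{1-c_j^2}=-\frac1{q-1},
\end{equation}
where $j$ is the type of $v$. This does not depend on $j$. So for every edge or triangle $\sigma$, the configurations $b_v|_{S(\sigma)}$, $v\in\sigma$, are congruent. We use these congruences to identify the subspaces
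\[
\spn\{b_v(a)-b_v(a'):a,a'\in S(\sigma)\}\subseteq W_v,\qquad v\in\sigma,
\]
with a single space $W_\sigma$. The identifications respect the inclusions $W_t\subseteq W_e$ for $e\subseteq t$. Inside $W_v$, the space $W_{vw}$ is the space $W(w)$ of Definition \ref{def:model}. Let $P_\sigma$ denote orthogonal projection onto $W_\sigma$.

\begin{definition}
A \emph{field} on a set of vertices $Y$ is a family $h=(h_v\in W_v)_{v\in Y}$ such that $P_{vw}h_v=P_{vw}h_w$ for each edge $vw$ in $Y$. Let $\mathcal F(Y)$ be the space of fields. For a simplex $\sigma$ in $Y$, the vector $h_\sigma=P_\sigma h_v$ does not depend on $v\in\sigma$. If $Y$ is finite, put
\[
Q_Y(h)=\sum_{\sigma\subseteq Y}(-1)^{\dim\sigma}\|h_\sigma\|^2 .
\]
\end{definition}

This alternating sum imitates the standard formula for the density of a Gaussian Markov field in terms of its marginals.

\begin{lemma}\label{lem:step}
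Let $v$ be addable to a finite set $Y$, and let $J$ be the orthogonal complement in $W_v$ of $U=\sum_{w\in\Lk(v)\cap Y}W_{vw}$. Then $h\mapsto(h|_Y,P_Jh_v)$ is a linear isomorphism $\mathcal F(Y\cup\{v\})\to\mathcal F(Y)\oplus J$, and
\[
Q_{Y\cup\{v\}}(h)=Q_Y(h)+\|P_Jh_v\|^2 .
\]
\end{lemma}

\begin{proof}
This is immediate if $\Lk(v)\cap Y$ is one vertex. Otherwise it consists of a point $x$ and lines $\ell_1,\dots,\ell_r$ through $x$. By Definition \ref{def:model} ii) there is an orthogonal decomposition
\[
U=W_{vx}\oplus\bigoplus_i\,(W_{v\ell_i}\ominus W_{vx\ell_i}).
\]
To extend a field $h$ on $Y$, we must choose $h_v$ with $P_{vx}h_v=P_{vx}h_x$ and $P_{v\ell_i}h_v=P_{v\ell_i}h_{\ell_i}$ for all $i$. These requirements agree on $W_{vx\ell_i}$, because this space lies in $W_{x\ell_i}$ and $h$ is a field on $Y$. So they determine $P_Uh_v$ uniquely and leave $P_Jh_v$ free. The same decomposition gives
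\[
\|P_Uh_v\|^2=\|h_{vx}\|^2+\sum_i\bigl(\|h_{v\ell_i}\|^2-\|h_{vx\ell_i}\|^2\bigr).
\]
Hence the simplices containing $v$ contribute $\|h_v\|^2-\|P_Uh_v\|^2$ to $Q_{Y\cup\{v\}}(h)$, as required.
\end{proof}

For a field $h$ on $X$, let $Q(h)$ be the supremum of $Q_Y(h)$ over all finite convex sets $Y$, and let
\[
\mathcal H=\{h\in\mathcal F(X):Q(h)<\infty\}.
\]
Call an enumeration $v_0,v_1,\dots$ of the vertices \emph{admissible} if each $v_i$ with $i\geq1$ is addable to $\{v_0,\dots,v_{i-1}\}$ and infinitely many initial segments are convex. By (S3) and Lemma \ref{lem:convex}, every vertex begins an admissible enumeration. So does every geodesic given by Lemma \ref{lem:geodesic}, listed in order.

Fix an admissible enumeration. Let $J_0=W_{v_0}$, and for $i\geq1$ let $J_i\subseteq W_{v_i}$ be the space given by Lemma \ref{lem:step}. That lemma identifies $\mathcal F(X)$ with $\prod_iJ_i$. By Lemmas \ref{lem:convex} and \ref{lem:step}, $Q_Y(h)$ is increasing in the convex set $Y$, and so
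\[
Q(h)=\sum_i\|P_{J_i}h_{v_i}\|^2 .
\]
Therefore $\mathcal H$ is a Hilbert space with squared norm $Q$, and it is the orthogonal sum of the $J_i$.

Taking $v_0=v$, we see that the adjoint of $h\mapsto h_v$ is an isometric embedding $W_v\to\mathcal H$. By the definition of a field, the embeddings of $W_v$ and $W_w$ agree on $W_{vw}$. From now on we regard each $W_\sigma$ as a subspace of $\mathcal H$. In any admissible enumeration, $J_i\subseteq W_{v_i}$ is embedded as the $i$th summand, and $h_{v_k}$ depends only on the coordinates of $h$ in $J_0,\dots,J_k$. Thus
\begin{equation}\label{eq:markov}
J_i\perp W_{v_k}\qquad\text{for all }k<i .
\end{equation}

The vectors $b_v(w)\in\mathcal H$ satisfy $b_w(v)=-b_v(w)$ and sum to zero around each triangle. As $X$ is simply connected, there is a map $b\colon X^{(0)}\to\mathcal H$ with $b(w)-b(v)=b_v(w)$ for every edge $vw$. The group $\Aut(X)$ acts on fields and preserves $Q$, and the resulting orthogonal representation satisfies $g\,b_v(w)=b_{gv}(gw)$. It is therefore the linear part of an affine isometric action for which $b$ is equivariant.

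\subsection{The action is proper}\label{subsec:proper}

Let $x_0,\dots,x_n$ be a geodesic as in Lemma \ref{lem:geodesic}. For $0\leq i<n$, let $e_i=x_ix_{i+1}$, and let $\mathcal A_i=b(x_i)+W_{e_i}$ be the affine span of $b(S(e_i))$.

\begin{lemma}\label{lem:five}
Any five consecutive spaces $\mathcal A_i$ have empty intersection.
\end{lemma}

\begin{proof}
After renumbering, suppose that $y\in\mathcal A_0\cap\dots\cap\mathcal A_4$. By \eqref{eq:dihedral}, and since $q\geq3$, the four vertices of two triangles on an edge $e$ have affinely independent images. So at most one simplex in $S(e)$ carries $y$.

Let $1\leq i\leq4$, and suppose that $x_i$ has type $2$ or $3$. Its neighbours $x_{i-1},x_{i+1}$ are distinct and non-adjacent, and $y-b(x_i)\in W_{e_{i-1}}\cap W_{e_i}$. By strong faithfulness, either $y=b(x_i)$, or $y$ lies on the affine line through $b(x_i)$ and $b(a)$, where $a$ is a common neighbour of $x_{i-1},x_i,x_{i+1}$. In either case $y$ is carried by a simplex $\sigma_i$ that lies in $S(e_{i-1})\cap S(e_i)$ and also in $\Lk(x_{i-1})\cap\Lk(x_{i+1})$.

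At least two of $x_1,\dots,x_4$ have type $2$ or $3$. Let $x_i,x_k$, with $i<k$, be the first two. If $k=i+1$, then $\sigma_i$ and $\sigma_k$ both lie in $S(e_i)$, and so are equal. Otherwise $k=i+2$ and $x_{i+1}$ has type $1$. Then $\sigma_i$ and $\sigma_k$ both lie in $\Lk(x_{i+1})$, and they are equal by faithfulness, applied with $\kappa=\kappa_1$. A vertex of $\sigma_i=\sigma_k$ is adjacent to both $x_{i-1}$ and $x_{k+1}$. This is a contradiction, as $d(x_{i-1},x_{k+1})\geq3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Join $x=x_0$ to $y=x_n$ by a geodesic as above. It begins an admissible enumeration, so \eqref{eq:markov} gives
\begin{equation}\label{eq:path}
W_{x_i}\ominus W_{e_{i-1}}\ \perp\ W_{x_0}+\dots+W_{x_{i-1}} .
\end{equation}
Let $p_i$ be the nearest point to $b(y)$ in the affine space $b(x_0)+W_{x_0}+\dots+W_{x_i}$. These spaces are nested and contain $b(x)$, and so
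\[
\|b(x)-b(y)\|^2\geq\sum_{i=1}^{n-1}\|p_i-p_{i-1}\|^2 .
\]
We claim that $p_i\in\mathcal A_i$. Certainly $p_{n-1}=b(y)\in\mathcal A_{n-1}$. If $p_i\in\mathcal A_i$, then $p_i-b(x_i)\in W_{x_i}$, and \eqref{eq:path} shows that
\[
p_{i-1}=b(x_i)+P_{e_{i-1}}\bigl(p_i-b(x_i)\bigr)\in\mathcal A_{i-1}.
\]

Now consider five consecutive spaces $\mathcal A_k,\dots,\mathcal A_{k+4}$. The non-negative quadratic function $\sum_{i=k+1}^{k+4}\|y_i-y_{i-1}\|^2$ attains its minimum on their product, and the minimum is positive by Lemma \ref{lem:five}. By \eqref{eq:path}, the configuration of these five spaces is determined up to isometry by the links of $x_{k+1},\dots,x_{k+4}$, the position of the geodesic in each link, and the way that consecutive links are matched along the triangles they share. There are finitely many possibilities, so the minimum is at least some $\varepsilon>0$ depending only on $X$ and the models. Summing over $\lfloor n/5\rfloor$ disjoint blocks of five proves the inequality. Since $X$ is locally finite, a group acting properly discontinuously on $X$ acts metrically properly on $\mathcal H$.
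\end{proof}

\section{Property FW for groups acting on triangle complexes}\label{sec:fw}

Let $X$ be as in Theorem \ref{thm:main}(ii), and let $\Gamma$ act freely and cocompactly on $X$. We assume that $\Gamma$ does not have Property FW, and work towards a contradiction.

There is a subgroup $H\leq\Gamma$ whose Schreier graph has at least two ends. Hence $Y=H\backslash X$ has an infinite set of vertices $\Omega$, with infinite complement, such that the set $\partial\Omega$ of edges with exactly one endpoint in $\Omega$ is finite. The complex $Y$ has the same links as $X$. It need not be simplicial, so we count the neighbours of a vertex with multiplicity, one for each vertex of its link. For a real function $u$ on the vertices of $Y$, define functions on $\Lk(v)$ by
\[
F_v(w)=u(w)-u(v),\qquad f_v(w)=F_v(w)/|vw| .
\]
Throughout this section, $C$ denotes a constant that may change from line to line.

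\subsection{A harmonic function of finite flux}

\begin{lemma}\label{lem:harmonic}
There is a non-constant function $u$ such that:
\begin{enumerate}[label=\roman*)]
\item for every $v$ we have $\sum_wf_v(w)=0$ and $|f_v|\leq1$;
\item $u$ is bounded below on $\Omega$ and bounded above outside $\Omega$;
\item $\sum_{v:|u(v)|\leq T}\|f_v\|^2\leq CT$ for all $T\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
View $Y^{(1)}$ as an electrical network in which an edge $vw$ has resistance $|vw|$. Choose vertices $a_n\in\Omega$ and $a_n'\notin\Omega$ tending to infinity. Exhaust $Y^{(1)}$ by an increasing sequence of finite connected subgraphs $Y_n$ containing $a_n$, $a_n'$, $\partial\Omega$ and a base vertex $o$. Let $u_n$ be the potential of the unit current from $a_n$ to $a_n'$ in $Y_n$, normalized by $u_n(o)=0$.

For any $t\in\R$, the edges of $Y_n$ on which $u_n-t$ changes sign carry a total current of at most $1$. In particular each edge carries a current of at most $1$, and so a subsequence of $(u_n)$ converges pointwise to a function $u$ satisfying i). The net current through $\partial\Omega$ is $1$, so $u$ is not constant. The $u_n$ are uniformly bounded on the endpoints of $\partial\Omega$, and so ii) follows from the maximum principle.

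By Fatou's lemma, the sum of $|f_v(w)|$ over the edges $vw$ with $u(v)<t<u(w)$ is at most $1$. Integrate this over $|t|\leq T+\operatorname{diam}\Delta$. An edge $vw$ with $|u(v)|\leq T$ contributes $|vw|\,f_v(w)^2$ to the integral, which gives iii).
\end{proof}

\subsection{Equality in the spectral criterion}

We fix $u$ as in Lemma \ref{lem:harmonic}. The identity \eqref{eq:bochner} below is a weighted form of the one used in \cite{Zuk,BS}. Since $u$ may have infinite energy, we cannot simply sum it over $Y$. The antipodal map disposes of the main error term.

\begin{lemma}\label{lem:eigen}
If $v$ has type $j$, then $f_v\in E(L_j)$.
\end{lemma}

\begin{proof}
For a triangle $t=vww'$ with $v$ of type $j$, put
\[
r(t,v)=|vw||vw'|\Bigl(c_j\bigl(f_v(w)^2+f_v(w')^2\bigr)-2f_v(w)f_v(w')\Bigr).
\]
Let $a_k$ be the length of the side of $t$ opposite the vertex of type $k$, and let $s_k$ be the slope of $u$ along this oriented side. Then
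\[
r(t,v)=a_{j-1}a_{j+1}\bigl(c_j(s_{j-1}^2+s_{j+1}^2)+2s_{j-1}s_{j+1}\bigr).
\]
In the Euclidean triangle $\Delta$ we have $a_k=a_{k+1}c_{k-1}+a_{k-1}c_{k+1}$, and so
\begin{equation}\label{eq:bochner}
\sum_{v\in t}r(t,v)=(a_1s_1+a_2s_2+a_3s_3)^2=0 .
\end{equation}
On the other hand, let $R_v=\sum_{t\ni v}r(t,v)$, and let $A$ be the adjacency matrix of $L_j$. The function $f_v$ is orthogonal to the constants, and the second eigenvalue of $A$ is $qc_j$. So for some $\delta>0$,
\begin{equation}\label{eq:gap}
R_v=a_{j-1}a_{j+1}\bigl(qc_j\|f_v\|^2-\langle Af_v,f_v\rangle\bigr)\geq\delta\dist(f_v,E(L_j))^2 .
\end{equation}

Fix a smooth, compactly supported function $\varphi\colon\R\to[0,1]$ with $\varphi(0)=1$. For $T\geq1$ put $\rho(x)=\varphi(x/T)^2$ and
\[
S_T=\sum_v\rho(u(v))R_v=\sum_t\sum_{w\in t}\rho(u(w))\,r(t,w).
\]
These sums converge absolutely by Lemma \ref{lem:harmonic} iii). Group the triangles according to their vertex $v$ of type $1$, and expand $\rho$ to first order at $u(v)$. The terms of order zero cancel by \eqref{eq:bochner}, and $|\rho''|\leq CT^{-2}$. Hence
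\[
S_T\leq\sum_v\Bigl(|\rho'(u(v))|\,|\Phi(f_v)|+CT^{-2}\|f_v\|^4\Bigr),
\]
where $v$ runs over the vertices of type $1$ with $|u(v)|\leq CT$, and
\[
\Phi(f_v)=\sum_{t\ni v}\sum_{w\in t}\bigl(u(w)-u(v)\bigr)r(t,w).
\]
Now $\Phi$ is a fixed cubic form on the space of functions on $L_1$, invariant under $\Aut(L_1)$. As $L_1$ is antipodal, $\Phi$ vanishes on $E(L_1)$. Therefore
\[
|\Phi(f_v)|\leq C\|f_v\|^2\dist(f_v,E(L_1))\leq C\|f_v\|^2\sqrt{R_v}.
\]
We also have $|\rho'|\leq CT^{-1}\sqrt\rho$, and the sum of $\|f_v\|^4$ over the relevant vertices is at most $CT$ by Lemma \ref{lem:harmonic}. The Cauchy--Schwarz inequality gives
\[
S_T\leq C\sqrt{S_T/T}+C/T .
\]
So $S_T\to0$ as $T\to\infty$. By \eqref{eq:gap}, every $R_v$ vanishes and $f_v\in E(L_j)$.
\end{proof}

At a vertex $v$ of type $j$, the eigenvalue equations now read
\begin{equation}\label{eq:eigen}
qF_v(\ell)=\kappa_j\sum_{x\in\ell}F_v(x),\qquad\qquad\sum_{\ell\ni x}F_v(\ell)=\kappa_jm_jF_v(x).
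\end{equation}

\subsection{The $p$-adic obstruction}

A \emph{$23$-edge} is an edge $e=vw$ of $Y$ with $v$ of type $2$ and $w$ of type $3$. Its \emph{increment} is $\iota(e)=u(w)-u(v)$, and its \emph{apexes} are the third vertices of the $q$ triangles containing it. We call $e$ \emph{level} if $u$ takes the same value at all of its apexes.

\begin{lemma}\label{lem:level}
There is a finite set $D\subseteq\R$ such that every $23$-edge either is level or has increment in $D$.
\end{lemma}

\begin{proof}
Let $\eta(e)$ be the average of $u$ over the apexes of $e=vw$. By \eqref{eq:eigen},
\[
\eta(e)=(1-\kappa_2c_2^2)\,u(v)+\kappa_2c_2^2\,u(w).
\]
Fix an antipodal involution of the link of each vertex of type $1$. If $t$ is a triangle on $e$ with apex $a$, then the involution at $a$ takes $t$ to a triangle whose $23$-edge we call $e'$. By Lemma \ref{lem:eigen} the involution negates $F_a$, and so
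\begin{equation}\label{eq:reflect}
\iota(e')=-\iota(e),\qquad\eta(e')=2u(a)-\eta(e).
\end{equation}
Joining each $e$ to the $q$ edges $e'$ obtained in this way makes the set of $23$-edges into a graph, possibly with loops and multiple edges. By \eqref{eq:reflect}, $|\iota|$ is constant on each component and $\eta$ is a harmonic function on this graph.

Let $\mathcal K$ be a component on which $\iota\neq0$. By Lemma \ref{lem:harmonic} iii), for each $T$ only finitely many $e\in\mathcal K$ satisfy $|\eta(e)|\leq T$. If $\eta$ is bounded above or below on $\mathcal K$, then it attains a maximum or a minimum, and so is constant. In this case \eqref{eq:reflect} shows that every edge in $\mathcal K$ is level.

Otherwise $u$ is unbounded in both directions on the union of the triangles containing an edge of $\mathcal K$. This union is connected, so by Lemma \ref{lem:harmonic} ii) it contains an edge of $\partial\Omega$. Only finitely many triangles contain an edge of $\partial\Omega$, so there are only finitely many such components $\mathcal K$. Let $D$ consist of $0$ and the increments occurring in them.
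\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Extend the $p$-adic absolute value of $\mathbb Q$ to a non-archimedean absolute value $|\cdot|_p$ on $\R$. Then $|q|_p=1$ and $|m_2|_p<1$. If $v$ has type $j$, then Lemma \ref{lem:eigen}, saturation and \eqref{eq:eigen} give
\begin{equation}\label{eq:saturated}
\max_x|F_v(x)|_p\leq\max_\ell\Bigl|\sum_{x\in\ell}F_v(x)\Bigr|_p=|\kappa_j|_p^{-1}\max_\ell|F_v(\ell)|_p .
\end{equation}
Let $M_j\in[0,\infty]$ be the supremum of $|u(w)-u(v)|_p$ over all edges $vw$ from type $j$ to type $j+1$. By \eqref{eq:saturated},
\begin{equation}\label{eq:cycle}
M_j\leq|\kappa_j|_p^{-1}M_{j-1}.
\end{equation}

We claim that $M_2\leq M_D:=\max_{a\in D}|a|_p$. Let $v$ have type $2$, so that the points of its link are $23$-edges, and let $M=\max_x|F_v(x)|_p$. If a line $\ell$ contains a level point $x$, then $F_v$ is constant on the lines through $x$, and \eqref{eq:eigen} gives
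\[
\sum_{x'\in\ell}F_v(x')=m_2F_v(x).
\]
If $\ell$ contains no level point, then its line sum is a sum of elements of $D$. So \eqref{eq:saturated} gives $M\leq\max(|m_2|_pM,M_D)$, and hence $M\leq M_D$. This proves the claim.

By \eqref{eq:cycle}, all the $M_j$ are therefore finite, and
\[
M_j\leq|\kappa_1\kappa_2\kappa_3|_p^{-1}M_j=|c_1c_2c_3|_pM_j=|m_1m_2m_3|_p^{1/2}M_j .
\]
As $|m_1m_2m_3|_p<1$, every $M_j$ is zero. Thus $u$ is constant, contrary to Lemma \ref{lem:harmonic}.
\end{proof}

\section{Application to generalized triangle groups}\label{sec:application}

We define the links in Section \ref{subsec:graphs}, construct their models in Section \ref{subsec:models}, and check faithfulness in Section \ref{subsec:faithful}. The corollaries are proved in Section \ref{subsec:groups}. Throughout, $q=2^n\geq1024$, $\F=\F_q$, and $m$ is an integer with $q/16\leq m\leq3q/8$. We write $c=\sqrt{m/q}$, and $\psi(a)=(-1)^{\operatorname{Tr}(a)}$ for the standard additive character of $\F$.

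\subsection{Graphs from polynomials}\label{subsec:graphs}

\begin{definition}
Let $K$ be either $\F_2$ or $\F$. Let $\mathcal C$ be the additive group of polynomials in $\F[\sX]$ of degree at most $m$ whose coefficient of $\sX^m$ lies in $K$, and let $V=\operatorname{Hom}(\mathcal C,\{\pm1\})$. For $s\in\F$, let $A_s\leq V$ be the group of characters $P\mapsto\psi(aP(s))$, $a\in\F$. The graph $L(m,K)$ has the elements of $V$ as points and the cosets of the subgroups $A_s$ as lines, with adjacency given by inclusion.
\end{definition}

The graphs $L(m,\F)$ are the Wenger graphs, whose spectrum is computed in \cite{CLL}. Let $\mathcal S\subseteq\mathcal C$ be the set of non-zero polynomials with $m$ distinct roots in $\F$. These are the polynomials $\lambda P_Z$, where $\lambda\in K^*$, the set $Z\subseteq\F$ has $m$ elements, and $P_Z=\prod_{z\in Z}(\sX+z)$.

\begin{lemma}\label{lem:graphs}
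The graph $L(m,K)$ is connected and $q$-regular, has girth at least $8$ and second eigenvalue $\sqrt{qm}$, and is $p$-saturated for every odd prime $p$. The graph $L(m,\F_2)$ is antipodal.
\end{lemma}

\begin{proof}
A polynomial in $\mathcal C$ vanishing on $\F$ is zero, so the $A_s$ generate $V$ and the graph is connected. Polynomials in $\mathcal C$ take arbitrary values at any three elements of $\F$. So each $A_s$ has order $q$, and any three of them generate their direct product. Hence the graph is $q$-regular and has no cycle of length $4$ or $6$.

The functions $\chi\mapsto\chi(P)$, $P\in\mathcal C$, form a basis for the functions on points. Each is an eigenfunction of the square of the adjacency matrix, with eigenvalue $q\cdot\#\{s:P(s)=0\}$. So the second eigenvalue is $\sqrt{qm}$, and any $f\in E(L(m,K))$ is given on points by
\[
f(\chi)=\sum_{P\in\mathcal S}a_P\chi(P),\qquad\text{where}\quad a_P=\frac1{|V|}\sum_\chi\chi(P)f(\chi).
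\]
If $s$ is a root of $P$, then $\chi(P)$ is constant on each coset of $A_s$. As $|V|$ is a power of $2$, it follows that each $a_P$, and so each $f(\chi)$, is a $\Z[1/2]$-linear combination of line sums.

If $K=\F_2$, let $z\in V$ send $P$ to $(-1)^a$, where $a$ is its coefficient of $\sX^m$. Then $z=-1$ on $\mathcal S$. So multiplication by $z$ negates $f$ on points, and hence also on lines.
\end{proof}

\subsection{Constructing the models}\label{subsec:models}

Let $1_s$ be the indicator function of the set $\{P\in\mathcal S:P(s)=0\}$, and note that $\sum_s1_s=m$. We extend every character $\theta\colon\F^*\to\mathbb C^*$, including the trivial one, by $\theta(0)=0$. Under the uniform measure on $\mathcal S$, the non-zero values of a polynomial at two places are very nearly independent and uniform. We correct the measure so that this holds exactly.

\begin{lemma}\label{lem:measure}
There is a probability measure $\mu$ on $\mathcal S$, with full support, such that for all $s\neq t$ in $\F$ and all non-trivial characters $\theta,\theta'$ of $\F^*$:
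\begin{enumerate}[label=\roman*)]
\item $\int1_s\,d\mu=m/q$ and $\int1_s1_t\,d\mu=m(m-1)/(q(q-1))$;
\item $\int\theta(P(s))\theta'(P(t))\,d\mu=0$ and $\int\theta(P(s))1_t(P)\,d\mu=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to treat $K=\F_2$, since for $K=\F$ we can multiply by an independent uniform element of $\F^*$. Let $\mu_0$ be the uniform measure on the polynomials $P_Z$. Let $T_0\subseteq T\subseteq\F$ with $|T|\leq4$, and let $\theta_s$, $s\in T-T_0$, be characters that are not all trivial. We claim that
\begin{equation}\label{eq:weil}
\Bigl|\int\prod_{s\in T_0}1_s(P)\prod_{s\in T-T_0}\theta_s(P(s))\,d\mu_0\Bigr|\leq\epsilon:=(q+1)\,e^{-(q-3\sqrt q-8)/18}.
\end{equation}
Put $\omega(z)=\prod_{s\in T-T_0}\theta_s(s+z)$. The left side of \eqref{eq:weil} is $\binom qm^{-1}$ times the modulus of the coefficient of $\zeta^{m-|T_0|}$ in $\prod_{z\notin T}(1+\zeta\omega(z))$. By Weil's bound \cite[Theorem 5.41]{LN}, a product of $k\geq1$ non-trivial characters of distinct monic linear polynomials has sum over $\F$ of modulus at most $(k-1)\sqrt q$. Thus $|\sum_{z\notin T}\omega(z)|\leq3\sqrt q+4$. Let $r=m/(q-m)<1$. For $|\zeta|=r$ and $z\notin T$,
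\[
|1+\zeta\omega(z)|\leq(1+r)\exp\Bigl(-\frac{r-\operatorname{Re}\zeta\omega(z)}{(1+r)^2}\Bigr).
\]
Also $r/(1+r)^2=c^2(1-c^2)>1/18$. By Cauchy's estimate, the coefficient has modulus at most $r^{-m}(1+r)^qe^{-(q-3\sqrt q-8)/18}$. Since $\binom qmr^m$ is the largest of the $q+1$ terms in the expansion of $(1+r)^q$, this proves \eqref{eq:weil}.

Let $\mathcal G$ be the set of integrands in ii). It has $N\leq q^4$ elements, and $N\epsilon<10^{-6}$ as $q\geq1024$. Consider the Gram matrix of $\mathcal G$ in $L^2(\mu_0)$. By \eqref{eq:weil}, its entries have modulus at most $\epsilon$ outside the following diagonal blocks. Each function $\theta(P(s))\theta'(P(t))$ forms a block by itself, with entry $\mu_0(s,t\notin Z)\geq1/20$. For fixed $s$ and $\theta$, the functions $\theta(P(s))1_t$, $t\neq s$, form a block. It is the sum of a constant matrix with non-negative entries and the identity matrix multiplied by
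\[
\frac{m(q-m)(q-m-1)}{q(q-1)(q-2)}\geq c^2(1-c^2)^2\geq\frac1{20}.
\]
So the least eigenvalue of the Gram matrix is at least $1/20-N\epsilon\geq1/40$.

Each $g\in\mathcal G$ has $|\int g\,d\mu_0|\leq\epsilon$. Hence there is a function $h=\sum_ga_g\overline g$ with $\|a\|_2\leq40\sqrt N\epsilon$ such that $\int(1+h)g\,d\mu_0=0$ for all $g\in\mathcal G$. In particular $|h|\leq40N\epsilon<1$. As $\mathcal G$ is closed under complex conjugation, we may replace $h$ by its real part. Normalizing $(1+h)\mu_0$ gives a probability measure with full support that satisfies ii).

Finally, the affine group of $\F$ acts on the sets $Z$, and it permutes $\mathcal G$ up to scalars because $P_{aZ+a'}(as+a')=a^mP_Z(s)$. Averaging over this group preserves ii). The group is $2$-transitive on $\F$, so the averaged measure also satisfies i).
\end{proof}

In the real space $L^2(\mathcal S,\mu)$, assign to the point $\chi$ and the line $\chi A_s$ the unit vectors
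\[
\xi_\chi=\chi|_{\mathcal S},\qquad\xi_{\chi A_s}=c^{-1}\chi1_s .
\]
Then
\begin{equation}\label{eq:books}
W(\chi)=\chi\cdot\spn\{1_t:t\in\F\},\qquad W(\chi A_s)=\chi\cdot\{\text{functions of }P(s)\}.
\end{equation}

\begin{lemma}\label{lem:model}
These vectors form an $m$-model of $L(m,K)$.
\end{lemma}

\begin{proof}
Summing the second identity of Lemma \ref{lem:measure} ii) over $t\neq s$ gives $\int\theta(P(s))\,d\mu=0$ for non-trivial $\theta$. So $P(s)$ is uniformly distributed on $\F^*$ when conditioned to be non-zero.

Adjacent vertices have inner product $c^{-1}\int1_s\,d\mu=c$. Two lines through a point have inner product $c^{-2}\int1_s1_t\,d\mu=(m-1)/(q-1)$. Two points on a line have inner product
\[
\int\psi(aP(s))\,d\mu=c^2-\frac{1-c^2}{q-1}=\frac{m-1}{q-1},
\]
where $a\neq0$. For Definition \ref{def:model} ii), we may multiply by a character and assume that the point is trivial. After complexifying, the orthogonal complement of $\spn(1,1_s)$ in $W(A_s)$ is spanned by the functions $\theta(P(s))$ with $\theta$ non-trivial. By Lemma \ref{lem:measure} ii), these are orthogonal to every $1_t$, and to every function of $P(t)$ for $t\neq s$.
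\end{proof}

\subsection{The models are faithful}\label{subsec:faithful}

Since $\mu$ has full support, an equality in $L^2(\mathcal S,\mu)$ holds at every element of $\mathcal S$. For $T\subseteq\F$, let $\mathcal S_k(T)$ be the set of monic polynomials of degree $k$ with $k$ distinct roots in $\F-T$.

\begin{lemma}\label{lem:span}
Let $k\leq m$ and $|T|\leq2$. Then $\mathcal S_k(T)$ spans the polynomials of degree at most $k$ over $\F$. The differences of its elements generate the additive group of polynomials of degree less than $k$.
\end{lemma}

\begin{proof}
The first statement is Lagrange interpolation. For the second, let $R\in\mathcal S_{k-1}(T)$. Then $(\sX+z)R\in\mathcal S_k(T)$ for more than $q/2$ values of $z$, and every element of $\F$ is a difference of two such values. So the differences include all scalar multiples of $R$, and we conclude by the first statement.
\end{proof}

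\begin{lemma}\label{lem:faithful}
The model of $L(m,\F_2)$ is faithful.
\end{lemma}

\begin{proof}
Fix $\kappa>1$. A vector carried by a simplex has the form $\chi g$, where $g=\beta+(1-\beta)\kappa1_s$. The simplex is the point $\chi$ if $\beta=1$, the line $\chi A_s$ if $\beta=0$, and the edge between them otherwise. Suppose that $\chi g=\chi'g'$, where $g'=\beta'+(1-\beta')\kappa1_t$. Then $|g|=|g'|$. If $\beta=1$ or $\beta'=1$, we are free to take $s=t$.

Suppose that $s=t$. Then $|\beta|=|\beta'|$ and $|\kappa+(1-\kappa)\beta|=|\kappa+(1-\kappa)\beta'|$, which together force $\beta=\beta'$. So $\chi=\chi'$ on the support of $g$. If $\beta\neq0$, the support contains $\mathcal S_m(\{s\})$. This set generates $\mathcal C$ by Lemma \ref{lem:span}, and so $\chi=\chi'$. If $\beta=0$, the support is $(\sX+s)\mathcal S_{m-1}(\{s\})$. This generates $\{P\in\mathcal C:P(s)=0\}$, and so $\chi A_s=\chi'A_s$. In both cases the two simplices agree.

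Now suppose that $s\neq t$ and $\beta,\beta'\neq1$. All four values of $(1_s,1_t)$ occur, so $|g|=|g'|$ is a non-zero constant. Then $\chi\chi'$ is constant on $\mathcal S_m(\{s,t\})$, and so on all of $\mathcal S$ by Lemma \ref{lem:span}. Thus $g=g'$ or $g=-g'$. This is impossible, as $g$ is a non-constant function of $1_s$ and $g'$ is a function of $1_t$.
\end{proof}

\begin{lemma}\label{lem:strong}
The model of $L(m,\F)$ is strongly faithful.
\end{lemma}

\begin{proof}
Here $\mathcal C$ is a vector space over $\F$, and each character has the form $\psi\circ x$ for a unique linear functional $x$. We write points additively as functionals, so that $A_s$ consists of the multiples of evaluation at $s$. We repeatedly use that for $a\neq0$, the sign $\psi(\lambda a)$ takes both values as $\lambda$ runs over $\F^*$.

Given $x$, and a set $Z$ with $s\notin Z$, put $r_Z=x(P_Z)/P_Z(s)$. If $P$ is the scalar multiple of $P_Z$ with $P(s)=y$, then $x(P)=yr_Z$. We first observe the following.
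\begin{quote}
$(*)$ If $x\notin A_s$, then $x(P_Z)\neq0$ for some $Z\ni s$, and $r_Z$ takes more than $q/2$ values as $Z\not\ni s$ varies.
\end{quote}
Indeed, Lemma \ref{lem:span} provides $R\in\mathcal S_{m-1}(\{s\})$ with $x((\sX+s)R)\neq0$. For $P_Z=(\sX+z)R$ we have
\[
r_Z=\frac{x(R)}{R(s)}+\frac{x((\sX+s)R)}{R(s)(s+z)},
\]
and these values are distinct for the $q-m$ possible choices of $z$.

After translating, there are four kinds of pairs of vertices to consider. In each case we use \eqref{eq:books} to write down a vector in the intersection.

\emph{Case a) The points $0$ and $x\neq0$.} Suppose that $g=(\psi\circ x)g'$, where $g=\sum_ta_t1_t$ and $g'$ also lies in the span of the $1_t$. Both $g$ and $g'$ depend only on $Z$. Varying $\lambda$ in $\lambda P_Z$ shows that $g(Z)=0$ whenever $x(P_Z)\neq0$.

Let $t\neq t'$, with $x\notin A_t\cup A_{t'}$, and put $R=\prod_{i=1}^{m-1}(\sX+z_i)$. By $(*)$, both $x((\sX+t)R)$ and $x((\sX+t')R)$ are non-zero polynomials in the $z_i$, of degree at most $1$ in each variable. Their product with $\prod_{i<k}(z_i+z_k)\prod_i(z_i+t)(z_i+t')$ has degree at most $m+2<q$ in each variable, and so is non-zero somewhere on $\F^{m-1}$. Thus $g$ vanishes on two sets that differ only by exchanging $t$ for $t'$, and therefore $a_t=a_{t'}$.

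The functional $x$ lies in at most one $A_s$. If it lies in none, then $g$ is constant, and so is zero. If $x\in A_s$, then $g$ is a function of $1_s$ that vanishes when $s\notin Z$. So $g$ is a multiple of $\xi_{A_s}$, and $A_s$ is the common neighbour of the two points.

\emph{Case b) The point $0$ and a line $x+A_s$ with $x\notin A_s$.} Suppose that $g(Z)=\psi(x(P))g'(P(s))$ for all $P=\lambda P_Z$. The first part of $(*)$ gives $g'(0)=0$. For $s\notin Z$ and $y\neq0$ we have $g(Z)=\psi(yr_Z)g'(y)$. Choose $Z,Z'$ with $r_Z\neq r_{Z'}$. Then $g(Z)=\psi(y(r_Z+r_{Z'}))g(Z')$ for all $y\neq0$. So $g(Z)=0$, and hence $g'=0$.

\emph{Case c) The lines $A_s$ and $x+A_s$ with $x\notin A_s$.} Suppose that $g(P(s))=\psi(x(P))g'(P(s))$. By $(*)$, $\psi\circ x$ takes both signs on each set $\{P\in\mathcal S:P(s)=y\}$, $y\in\F$. So $g=0$.

\emph{Case d) The lines $A_s$ and $x+A_t$ with $s\neq t$.} Suppose that $g(P(s))=\psi(x(P))g'(P(t))$, and restrict to the polynomials with $P(t)=0$. On these, $P(s)$ still takes every value. If $g'(0)=0$ then $g=0$. Otherwise $\psi(yr_Z)=g(y)/g'(0)$ for all $y\neq0$ and all $Z$ containing $t$ but not $s$. So $r_Z$ has a constant value $r$ on these sets. Let $x'\in A_s$ be the functional $P\mapsto rP(s)$. Then $x+x'$ vanishes on $(\sX+t)\mathcal S_{m-1}(\{s,t\})$, and so lies in $A_t$ by Lemma \ref{lem:span}. Thus the two lines meet at $x'$, and $g(y)=g'(0)\psi(ry)$ for all $y\in\F$. The vector is therefore a multiple of $\xi_{x'}$.
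\end{proof}

\subsection{The groups}\label{subsec:groups}

The additive group $B=\F$ acts on $\mathcal C$ by translating the variable. The dual action on $V$ permutes the subgroups $A_s$ simply transitively. So the finite $2$-group
\[
H(m,K)=V\rtimes B
\]
acts simply transitively on the edges of $L(m,K)$. The stabilizer of the trivial point is $B$, and the stabilizer of the line $A_0$ is $A=A_0\cong\F$. Thus $L(m,K)$ is the coset graph of $H(m,K)$ with respect to $A$ and $B$.

\begin{definition}\label{def:group}
Let
\[
H_1=H(3q/8,\F_2),\qquad H_2=H(3q/8,\F),\qquad H_3=H(q/16,\F),
\]
and let $A^{(j)},B^{(j)}\leq H_j$ be the two copies of $\F$ just described. The group $G_q$ is the quotient of $H_1*H_2*H_3$ obtained by identifying $B^{(j)}$ with $A^{(j+1)}$ for each $j\in\Z/3$.
\end{definition}

This is a generalized triangle group in the sense of \cite{CCKW}, with non-cyclic edge groups. A cyclic arrangement of groups of polynomials extended by translations also underlies the Kazhdan groups of Caprace--Kassabov \cite{CK}.

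\begin{proof}[Proof of Corollary \ref{cor:groups}]
The three coset graphs have girth at least $8$ by Lemma \ref{lem:graphs}. So the triangle of groups is negatively curved when it is modelled on the hyperbolic triangle with all angles $\pi/4$. By the Gersten--Stallings theorem \cite[Chapter II.12]{BH} it is developable. Hence $G_q$ acts on a $CAT(-1)$ triangle complex $X$ with links
\[
L_1=L(3q/8,\F_2),\qquad L_2=L(3q/8,\F),\qquad L_3=L(q/16,\F).
\]
The action is simply transitive on triangles, and the vertex stabilizers are the conjugates of the $H_j$. So $G_q$ is hyperbolic. It is infinite, since geodesics in $X$ can be extended indefinitely.

The integers $q,3q/8,3q/8,q/16$ are critical: if $\cos^2\alpha=3/8$, then $\cos(\pi-2\alpha)=1/4$. By Lemmas \ref{lem:model}, \ref{lem:faithful} and \ref{lem:strong}, Theorem \ref{thm:main}(i) applies, and so $G_q$ has the Haagerup property.

Each $H_j$ has a retraction onto $B^{(j)}$ that kills $A^{(j)}$. It also has a retraction onto $A^{(j)}$ that kills $B^{(j)}$, given by restricting characters to the constant polynomials. The identity on $H_j$ and the retractions $H_{j+1}\to A^{(j+1)}=B^{(j)}$ and $H_{j-1}\to B^{(j-1)}=A^{(j)}$ combine to give a retraction $G_q\to H_j$. Let $\Gamma_q$ be the kernel of the resulting map $G_q\to H_1\times H_2\times H_3$. It has finite index and meets every vertex stabilizer trivially. So it acts freely and cocompactly on $X$, and it is the fundamental group of the finite, locally $CAT(-1)$ complex $\Gamma_q\backslash X$.

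By Lemma \ref{lem:graphs}, Theorem \ref{thm:main}(ii) applies with $p=3$. Thus $\Gamma_q$ has Property FW. This property is equivalent to all actions on $CAT(0)$ cube complexes having bounded orbits \cite{Cor13}, so it passes to the finite-index overgroup $G_q$. Finally, an infinite group with Property FW is one-ended, so $G_q$ is non-elementary.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:walls}]
Take the group $\Gamma_q$. It has the Haagerup property, and so acts properly on a space with measured walls \cite{CMV}. Every finite-index subgroup of $\Gamma_q$ acts freely and cocompactly on $X$, and so has Property FW by Theorem \ref{thm:main}(ii). Such a subgroup has no codimension-$1$ subgroup, and fixes a point in every action on a tree. Hence it has finite abelianization and does not split.
\end{proof}

\end{document}
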